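\documentclass[10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}\newcommand{\FF}{\mathbb F}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\bx}{\mathbf x}\newcommand{\Fr}{\mathbf F}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
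\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{COUNTING $\ell$-ADIC LOCAL SYSTEMS ON A CURVE\\ THROUGH THE HALL ALGEBRA}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Nous red\'emontrons le th\'eor\`eme de H.~Yu sur le nombre de syst\`emes locaux $\ell$-adiques irr\'eductibles fix\'es par le Frobenius sur une courbe projective. La formule des traces est remplac\'ee par deux calculs de la dimension gradu\'ee d'une sous-alg\`ebre de l'alg\`ebre de Hall.
\end{abstract}

\renewcommand{\abstractname}{Abstract}
\begin{abstract}
H.~Yu proved that the number of Frobenius-fixed irreducible $\ell$-adic local systems of given rank on a smooth projective curve over a finite field is a universal integral polynomial in the Weil numbers of the curve. We give a short proof of his theorem, including the dominant term, the divisibility by the order of the Jacobian and the Euler characteristic. In place of the trace formula we compute the graded dimension of one subalgebra of the Hall algebra in two ways, once with vector bundles and once with symmetric polynomials.
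\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}
Fix a smooth, projective, geometrically connected curve $X_1$ of genus $g\ge2$ over $\FF_q$. Write $X_k$ and $X$ for its base changes to $\FF_{q^k}$ and to an algebraic closure. For a prime $\ell\nmid q$, the Frobenius pull-back $\Fr^*$ permutes the set $E_n^{(\ell)}$ of isomorphism classes of irreducible $\overline\QQ_\ell$-local systems of rank $n$ on $X$. The numbers to be computed are
\[ C_n(X_k)=\bigl|(E_n^{(\ell)})^{\Fr^{*k}}\bigr|. \]

Drinfeld \cite{Dr} found that $C_2(X_k)$ depends on $k$ like the number of points of a variety. Deligne \cite{De} conjectured the same in all ranks, also with ramification, and Deligne and Flicker \cite{DF} treated a case with unipotent ramification. The unramified conjecture was proved by Yu \cite{Yu}, by evaluating both sides of the Arthur--Lafforgue trace formula. Abe and Yu \cite{AY} have since expressed $C_n(X_k)$ as a Lefschetz number on a $p$-adic analytic space, leaving open the determination of the action on its cohomology. We know of no earlier proof of Yu's theorem other than his own. The purpose of this article is to give a simpler one.

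Let $\sigma_1,\dots,\sigma_g,q/\sigma_1,\dots,q/\sigma_g$ be the eigenvalues of Frobenius on $H^1(X,\overline\QQ_\ell)$. Let
\[ \cR_g\subset\ZZ[z_1,\dots,z_g,tz_1^{-1},\dots,tz_g^{-1}] \]
be the subring of elements invariant under the permutations of the $z_i$ and the substitutions $z_i\mapsto tz_i^{-1}$. Give $t$ weight $2$ and each $z_i$ weight $1$. Put $J=\prod_{i=1}^g(1-z_i)(1-tz_i^{-1})$, and let $\mu$ be the M\"obius function.

\begin{thm}[Yu]\label{main}
Let $g\ge2$ and $n\ge1$.
\begin{enumerate}
\item There is a unique $P_{g,n}\in\cR_g$ such that
\[ C_n(X_k)=P_{g,n}(q^k,\sigma_1^k,\dots,\sigma_g^k) \]
for all $q$, all curves $X_1/\FF_q$ of genus $g$ as above, all $\ell\nmid q$ and all $k\ge1$. Its part of highest weight is $t^{(g-1)n^2+1}$.
\item The quotient $Q_{g,n}=P_{g,n}/J$ lies in $\cR_g$, so that $|\mathrm{Pic}^0_{X_1}(\FF_{q^k})|$ divides $C_n(X_k)$. Moreover
\[ Q_{g,n}(1,1,\dots,1)=\sum_{l\mid n}\mu(l)\mu(n/l)\,l^{2g-3}. \]
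\end{enumerate}
\end{thm}

\subsection{The approach}
As in \cite{Yu}, we compare the $C_r(X_k)$ with the number $A_{n,e}(X_1)$ of indecomposable vector bundles of rank $n$ and degree $e$ on $X_1$, which is known from the work of Schiffmann and Mellit. Define $\Phi_a\in\QQ[[z]]$ and $Z\in\QQ((z))[[T]]$ by
\begin{align}
\sum_{a\ge0}\Phi_a(z)w^a&=\exp\Bigl(\sum_{r,k\ge1}\frac{C_r(X_k)\,w^{rk}}{k(1-z^k)}\Bigr),\label{Phi}\\
Z(T,z)&=\sum_{\lambda=(1^{a_1}2^{a_2}\cdots)}T^{|\lambda|}\,z^{-(g-1)\langle\lambda,\lambda\rangle}\prod_{j\ge1}\Phi_{a_j}(z).\label{Z}
\end{align}
Here $\lambda$ runs over all partitions and $\langle\lambda,\lambda\rangle=\sum_{j,j'}a_ja_{j'}\min(j,j')$. Square brackets will denote extraction of a coefficient.

\begin{thm}\label{formula}
If $e$ is prime to $n$ and $e>n(n-1)(2g-2)$, then $A_{n,e}(X_1)=[T^nz^e]\log Z$.
\end{thm}

\begin{ex}
Write $C_r=C_r(X_1)$. For such $e$ the theorem gives $A_{1,e}=C_1$ and
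\begin{align*}
A_{2,e}&=C_2+(g-1)C_1^2+C_1,\\
A_{3,e}&=C_3+(g-1)C_1\bigl(4C_2+C_1(X_2)+2(g-1)C_1^2+2C_1\bigr)+C_1,
\end{align*}
in agreement with the introduction of \cite{Yu}.
\end{ex}

The proof takes place in the Hall algebra $\cH$ of finitely supported functions on vector bundles. Its graded pieces are infinite-dimensional, so we work in a subalgebra. Section~\ref{geom} shows, by an argument with leading terms, that $A_{n,e}(X_1)$ can be read off from the Hilbert series of any subalgebra satisfying three simple axioms. On the other hand, the constant term formula for Eisenstein series identifies $\cH$ with an algebra of symmetric Laurent polynomials. In that model we exhibit a subalgebra which has Hilbert series $Z$ (Section~\ref{shuffle}) and satisfies the axioms (Section~\ref{spec}). Theorem~\ref{main} is deduced in Section~\ref{last}.

We quote the Langlands correspondence for $GL_n$ together with purity, the classical theory of unramified cusp forms and of constant terms, and the Schiffmann--Mellit theorem. All of these are also inputs of \cite{Yu}. Beyond them we need no trace formula, no spectral decomposition and no classification of the residual spectrum. The $(G,M)$-families and matrix-tree computations of \cite{Yu} disappear. The integrality of $P_{g,n}$, obtained there from congruences between binomial coefficients, takes a few lines (Lemma~\ref{U}).

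\subsection{Credits}
The polynomial model of $\cH$ is due to Kapranov, Schiffmann and Vasserot \cite{KSV}. Negu\c t, Sala and Schiffmann \cite{NSS} studied it using the Riemann hypothesis and the functional equation, as we do. The filtration in Section~\ref{shuffle} is the Gordon filtration of \cite{FHHSY}. Lemmas~\ref{div} and~\ref{col} and their combination are close to arguments of Jindal and Negu\c t for quivers \cite[\S2]{JN}, which build on earlier work of Negu\c t. The series \eqref{Z} has the shape of Hua's formula \cite{Hua}; a related appearance of that formula for Coulomb branches is reported in the introduction of \cite{JN}. For quivers, Bozec and Schiffmann \cite{BS} counted cuspidal functions from the dimension of a Hall algebra. Truncating to nonnegative slopes and taking a logarithm in large degree is Schiffmann's device \cite{Sch}.

From \cite{Yu} we take the comparison with $A_{n,e}$, the Whittaker argument in Proposition~\ref{cusp}, the cohomological description of the $L$-functions, and the use of linear terms to find $Q_{g,n}(1,\dots,1)$. No statement of \cite{Yu} is assumed. What appears to be new is Theorem~\ref{G}, the admissible subalgebra of Theorem~\ref{Sp}, and the resulting proof.

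\section{Reduction of the problem}

\subsection{Local systems and representations of the Weil group}
Fix an isomorphism $\overline\QQ_\ell\cong\CC$. Let $I$ be the set of finite orbits of $\Fr^*$ on $\coprod_{r\ge1}E_r^{(\ell)}$. For $i\in I$, let $d_i$ be the size of the orbit and $r_i$ the sum of the ranks of its members. Thus $d_i\mid r_i$, and
\begin{equation}\label{orbits}
C_r(X_k)=\sum_{i\,:\ r_i=rd_i,\ d_i\mid k}d_i .
\end{equation}
The Weil group of $X_1$ is $\pi\rtimes\ZZ$, where $\pi=\pi_1(X)$. A \emph{twist} of a representation is its product with a character $x^{\deg}$, $x\in\CC^\times$.

\begin{lem}\label{weil}
The irreducible $\ell$-adic representations of the Weil group are, up to twist, indexed by $I$. The representation $\rho_i$ restricts on $\pi$ to the sum of the members of $i$, and $\rho_i\otimes x^{\deg}\cong\rho_i$ if and only if $x^{d_i}=1$.
\end{lem}
\begin{proof}
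A member of an orbit of size $d$ extends to a representation $\rho'$ of $\pi\rtimes d\ZZ$ by the choice of an intertwiner. By Schur's lemma the extensions form a torsor under the characters of $d\ZZ$. The representation induced from $\rho'$ is irreducible, since its restriction to $\pi$ has $d$ distinct constituents, permuted transitively. It determines $\rho'$, and the twist by $x^{\deg}$ multiplies the intertwiner by $x^d$.

Conversely, let $\rho$ be irreducible. Then $\rho|_\pi$ is semisimple and its constituents have finite orbits. Extend one of them to $\rho'$ as above. An eigenvector of $d\ZZ$ in $\Hom_\pi(\rho',\rho)$ embeds a twist of $\rho'$ in $\rho$, so $\rho$ is induced from that twist.
\end{proof}

\subsection{Vector bundles and the Hall algebra}
Bundles are vector bundles on $X_1$, up to isomorphism. Put $\gamma=2g-2$. For $\cE$ of rank $n$, let $\nu_1(\cE)\ge\dots\ge\nu_n(\cE)$ be its Harder--Narasimhan slopes, each repeated according to its rank. Write $\nu_{\max}=\nu_1$ and $\nu_{\min}=\nu_n$, with $\nu_{\max}(0)=-\infty$ and $\nu_{\min}(0)=+\infty$. Only finitely many bundles of given rank and degree have $\nu_{\max}$ below a given bound.

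Write $\cE'\ll\cE''$ if $\nu_{\max}(\cE')+\gamma<\nu_{\min}(\cE'')$. In that case $\Ext^1(\cE',\cE'')=0$, by Serre duality. Hence a bundle with two consecutive slopes more than $\gamma$ apart is a sum $\cE'\oplus\cE''$ of nonzero bundles with $\cE'\ll\cE''$. Every other nonzero bundle, in particular every indecomposable one, satisfies
\begin{equation}\label{spread}
\nu_{\max}(\cE)-\nu_{\min}(\cE)\le(\rk\cE-1)\gamma .
\end{equation}

The Hall algebra $\cH=\bigoplus\cH_{n,e}$ is the space of finitely supported complex functions on the set of bundles, graded by rank and degree. With $\chi=\dim\Hom-\dim\Ext^1$, its product and bilinear form are
\[ (f*f')(\cE)=\sum_{\cF\subset\cE}q^{\chi(\cE/\cF,\cF)/2}f(\cE/\cF)f'(\cF),\qquad
\langle f,f'\rangle=\sum_\cE\frac{f(\cE)f'(\cE)}{|\Aut\cE|}, \]
where $\cF$ runs over subbundles. Let $\delta_\cE$ be the characteristic function of $\cE$. The product is associative with unit $\delta_0$. The function $\delta_{\cE'}*\delta_{\cE''}$ is positive on the middle terms of the extensions $0\to\cE''\to\cE\to\cE'\to0$, and zero elsewhere. So
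\begin{equation}\label{split}
\cE'\ll\cE''\quad\Longrightarrow\quad\delta_{\cE'}*\delta_{\cE''}\in\mathbb R_{>0}\,\delta_{\cE'\oplus\cE''}.
\end{equation}

For $h\in\cH$ define $\partial_h:\cH\to\cH$ by $\langle\partial_hf,f'\rangle=\langle f,f'*h\rangle$. The function $\partial_hf$ has finite support because the $\Hom$ sets between bundles are finite. One has $\partial_{h*h'}=\partial_h\partial_{h'}$.

\subsection{Passage to the automorphic side}
For $n\ge1$, let $\mathcal D_{n,e}\subset\cH_{n,e}$ be the span of the products $\delta_{\cE'}*\delta_{\cE''}$ with $\cE',\cE''\ne0$. Its orthogonal $\cV_{n,e}$ is the space of unramified cusp forms of rank $n$ supported in degree $e$. By \eqref{spread} and \eqref{split}, $\mathcal D_{n,e}$ contains all but finitely many of the $\delta_\cE$. It is spanned by real functions, on which the form is positive definite. Therefore $\cV_{n,e}$ is finite-dimensional and $\cH_{n,e}=\mathcal D_{n,e}\oplus\cV_{n,e}$. By induction on the rank,
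\begin{equation}\label{gen}
\cV=\textstyle\bigoplus\cV_{n,e}\ \text{ generates the algebra }\cH .
\end{equation}

We use the Langlands correspondence \cite[VI.9, VI.10]{La} and multiplicity one \cite{Sha} in the following form. The cuspidal Hecke eigenforms on bundles of rank $r$, up to scalars, correspond bijectively to the irreducible representations of rank $r$ of the Weil group. We normalise the bijection so that multiplication by $x^{\deg\cE}$ corresponds to the twist by $x^{\deg}$. Fix a line bundle $\cL$ of degree $1$. The cusp forms invariant under $\otimes\cL$ have a basis of eigenforms, and the corresponding representations are pure of weight $0$.

Let $\varphi_i$ be an eigenform attached to $\rho_i$. We choose the twist so that $\varphi_i$ is invariant under $\otimes\cL$. Let $\varphi_{i,k}\in\cV_{r_i,k}$ be its restriction to degree $k$.

\begin{prop}\label{cusp}
One has $\varphi_{i,k}=0$ unless $d_i\mid k$. The $\varphi_{i,k}$ with $i\in I$ and $d_i\mid k$ form a basis of $\cV$. In particular only finitely many $i$ have a given $r_i$, and the $C_r(X_k)$ are finite.
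\end{prop}
\begin{proof}
Put $r=r_i$ and $d=d_i$. If $x^d=1$, then $x^{\deg}\varphi_i$ is proportional to $\varphi_i$ by Lemma~\ref{weil}. So $\varphi_i$ is supported on one class of degrees modulo $d$. The first Whittaker coefficient of an unramified cuspidal eigenform is nonzero \cite{Sha,Shi}. This coefficient is a linear combination of values at successive extensions of $\mathcal O,\omega,\dots,\omega^{r-1}$, where $\omega$ is the canonical bundle. Such bundles have degree $r(r-1)(g-1)$, so the class is $0$.

The forms $x^{\deg}\varphi_i$, with $r_i=r$ and $x$ running over the $r$-th roots of unity modulo the $d_i$-th roots of unity, are a basis of the $\cL$-invariant cusp forms of rank $r$. Fourier inversion on $\ZZ/r\ZZ$ gives the result.
\end{proof}

\section{The geometric side}\label{geom}

\subsection{Admissible subalgebras and indecomposable bundles}

\begin{defn}
A graded subalgebra $\cK\subset\cH$ is \emph{admissible} if
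\begin{enumerate}
\item[(A1)] $\delta_\cE\in\cK$ whenever $\nu_{\min}(\cE)\ge0$;
\item[(A2)] $\partial_h\cK\subset\cK$ for all $h\in\cH$;
\item[(A3)] each $\cK_{n,e}$ is finite-dimensional, and for fixed $n$ it vanishes when $e$ is sufficiently negative.
\end{enumerate}
Its Hilbert series is $Z_\cK=\sum\dim\cK_{n,e}\,T^nz^e\in1+T\,\ZZ((z))[[T]]$.
\end{defn}

\begin{thm}\label{G}
Let $\cK$ be admissible. If $e$ is prime to $n$ and $e>n(n-1)\gamma$, then
\[ [T^nz^e]\log Z_\cK=A_{n,e}(X_1). \]
\end{thm}

\subsection{Proof of Theorem \ref{G}}
Order the bundles of given rank and degree by comparing their sequences $(\nu_1,\nu_2,\dots)$ lexicographically. Break ties by comparing the multiplicities of their indecomposable summands lexicographically, for a fixed total order on the indecomposables. This gives a total order, and $\cF\le\cF'$ if and only if $\cF\oplus\cE\le\cF'\oplus\cE$.

The \emph{leading term} of a nonzero homogeneous function is the largest bundle in its support. Let $\Lambda$ be the set of leading terms of elements of $\cK$, and put $m_\cE=T^{\rk\cE}z^{\deg\cE}$. Gaussian elimination gives $Z_\cK=\sum_{\cE\in\Lambda}m_\cE$.

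\begin{lem}\label{lead}
Suppose that $\cE'\ll\cE''$ and $\nu_{\min}(\cE'')\ge0$. Then $\cE'\oplus\cE''\in\Lambda$ if and only if $\cE'\in\Lambda$.
\end{lem}
\begin{proof}
By (A1) we may assume that both bundles are nonzero. Let $f\in\cK$ have leading term $\cE'$. Every $\cF$ in its support satisfies $\cF\ll\cE''$. By \eqref{split}, the element $f*\delta_{\cE''}$ of $\cK$ has leading term $\cE'\oplus\cE''$.

Conversely, let $f\in\cK$ have leading term $\cE'\oplus\cE''$, and put $f'=\partial_hf\in\cK$ with $h=\delta_{\cE''}$. By \eqref{split}, $f'(\cE')\ne0$. Suppose $f'(\cF)\neq0$. Then there is an extension
\[ 0\to\cE''\to\cE\to\cF\to0\qquad\text{with}\quad\cE\le\cE'\oplus\cE''. \]
Let $p=\rk\cE''$. The Harder--Narasimhan filtration indexed by slopes is functorial, so $\nu_a(\cE)\ge\nu_a(\cE'')$ for $a\le p$. The inequality $\cE\le\cE'\oplus\cE''$ forces equality for all $a\le p$, and then $\nu_{p+1}(\cE)\le\nu_{\max}(\cE')$. Thus the part of $\cE$ of slopes $\ge\nu_{\min}(\cE'')$ has rank $p$. It contains the subbundle $\cE''$, so equals it. Hence $\nu_{\max}(\cF)=\nu_{p+1}(\cE)$ and $\cF\ll\cE''$. The extension splits, which gives $\cF\le\cE'$. So $f'$ has leading term $\cE'$.
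\end{proof}

Call a bundle \emph{reduced} if it has no decomposition as in Lemma~\ref{lead} with $\cE''\ne0$. Every bundle is uniquely of the form
\[ \cB\oplus\cE'',\qquad\cB\text{ reduced},\quad\cB\ll\cE'',\quad\nu_{\min}(\cE'')\ge0. \]
Indeed, $\cE''$ must be the largest step of the Harder--Narasimhan filtration for which the last two conditions hold. In a reduced bundle, each nonnegative slope $\nu_a$ is followed by a slope $\nu_{a+1}\ge\nu_a-\gamma$. Therefore
\begin{equation}\label{red}
\nu_{\max}(\cB)<(\rk\cB-1)\gamma .
\end{equation}

Let $\cI$ run over the indecomposable bundles with $\nu_{\min}\ge0$, and put $N=\prod_\cI(1-m_\cI)^{-1}$. Lemma~\ref{lead} and the Krull--Schmidt theorem give
\[ Z_\cK=\sum_{\cB\in\Lambda\text{ reduced}}m_\cB\prod_{\cI\,:\,\cB\ll\cI}(1-m_\cI)^{-1},
\qquad\text{so}\qquad
\frac{Z_\cK}{N}=\sum_{\cB\in\Lambda\text{ reduced}}m_\cB\prod_{\cI\,:\,\cB\not\ll\cI}(1-m_\cI). \]
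The bundle $\cB=0$ contributes $1$ to the last sum. If $\cB\not\ll\cI$, then \eqref{spread} and \eqref{red} give $\nu_{\max}(\cI)<(\rk\cB+\rk\cI-1)\gamma$. So all bundles that contribute to $Z_\cK/N$ modulo $T^{n+1}$ have slopes at most $(n-1)\gamma$. Every monomial $T^az^b$ of $Z_\cK/N$ with $a\le n$ thus satisfies $b\le a(n-1)\gamma$, and the same holds for its logarithm. For $e>n(n-1)\gamma$ we conclude that
\[ [T^nz^e]\log Z_\cK=[T^nz^e]\log N=[T^nz^e]\sum_\cI\sum_{k\ge1}m_\cI^k/k. \]
Only $k=1$ contributes, since $(n,e)=1$. By \eqref{spread}, every indecomposable bundle of rank $n$ and degree $e$ has $\nu_{\min}\ge0$. The coefficient is therefore $A_{n,e}(X_1)$.\qed

\section{Some results on shuffle algebras}\label{shuffle}
This section concerns only Laurent polynomials. From the preceding ones it uses the integers $d_i\mid r_i$ and the finiteness of the number of $i$ with given $r_i$, and at the very end \eqref{orbits}.

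\subsection{Notation and statement}\label{data}
Put $\kappa_{ii'}=(g-1)r_ir_{i'}$ for $i\ne i'$, and $\kappa_{ii}=(g-1)r_i^2+d_i$. Suppose given Laurent polynomials $\theta_{ii'}\in\CC[s^{\pm d_i}]\cap\CC[s^{\pm d_{i'}}]$ such that
\begin{enumerate}
\item[(T1)] $\theta_{ii'}$ has order $-\kappa_{ii'}$ at $s=0$;
\item[(T2)] its zeros in $\CC^\times$ lie on the circle $|s|=q^{1/2}$;
\item[(T3)] $\theta_{i'i}(1/s)=\theta_{ii'}(qs)$.
\end{enumerate}
Put $\eta_{ii}(s)=1-(qs)^{d_i}$, put $\eta_{ii'}=1$ for $i\ne i'$, and define
\[ \zeta_{ii'}(s)=\theta_{ii'}(s)\,\frac{\eta_{ii'}(s)}{\eta_{ii'}(s/q)}. \]

Every variable $x$ will carry a \emph{colour} $i(x)\in I$. We write $d_x,r_x,\kappa_{xx'}$ and $\theta(x/x')$, $\eta(x/x')$, $\zeta(x/x')$, the indices being the colours of $x$ and $x'$. Let $\ord_x$ denote the order at $x=0$. By (T1) and (T3),
\begin{equation}\label{ordz}
\ord_x\zeta(x/x')=\ord_x\zeta(x'/x)=-\kappa_{xx'}.
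\end{equation}

For a finite set $\bx$ of coloured variables, put $\mathcal O(\bx)=\CC[x^{\pm d_x}:x\in\bx]$. An element $R$ of the \emph{shuffle algebra} $\cS$ assigns to each $\bx$ an element $R(\bx)\in\mathcal O(\bx)$. It must be compatible with colour-preserving bijections, and zero for all but finitely many multisets of colours. The algebra is graded by the rank $\sum_{x\in\bx}r_x$ and by the total degree. Its product is
\[ (R*R')(\bx)=\sum_{\bx=\bx'\sqcup\bx''}R(\bx')R'(\bx'')\prod_{x'\in\bx',\,x''\in\bx''}\zeta(x'/x''). \]
The sum is symmetric and has at most simple poles along the diagonals $x^{d_i}=x'^{d_i}$, where $x,x'$ have the same colour $i$. So it has no poles.

Let $\cS^\circ$ be the subalgebra generated by the elements in one variable. It is spanned by the symmetrisations, over colour-preserving permutations, of the expressions
\begin{equation}\label{term}
f\prod_{x\prec x'}\zeta(x/x'),\qquad f\in\mathcal O(\bx),\quad\prec\text{ a total order on }\bx .
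\end{equation}

A \emph{string} of colour $i$ and length $j\ge1$ is the specialisation of $j$ variables of colour $i$ to $y,\,q^{-1}y,\dots,q^{1-j}y$, in this order, where $y$ is an indeterminate. No denominator vanishes when disjoint sets of variables are specialised to strings with independent indeterminates. Since $\zeta_{ii}(q^{-1})=0$, we have the following rule.
\begin{quote}
$(*)$ When a shuffle product is evaluated on strings, a term vanishes unless the successive members of each string are assigned to factors in weakly increasing order. Likewise \eqref{term} vanishes unless $\prec$ induces the given order on each string.
\end{quote}

\begin{defn}
Let $\cS^+$ be the space of $R\in\cS^\circ$ such that, for every string of colour $i$ and length $j$ and every set $\bx$ of further variables,
\begin{equation}\label{bound}
\ord_yR(y,q^{-1}y,\dots,q^{1-j}y;\bx)\ge-j\Bigl((g-1)r_i^2+\sum_{x\in\bx}\kappa_{i,i(x)}\Bigr).
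\end{equation}
\end{defn}

This is a graded subalgebra. Indeed, by $(*)$, each nonzero term of a product $R*R'$ cuts the string into two strings, possibly empty. The bounds for $R$ and $R'$ and the orders \eqref{ordz} then add up to \eqref{bound}.

\begin{thm}\label{Hilb}
The Hilbert series of $\cS^+$ is the series $Z$ of \eqref{Z}.
\end{thm}

\subsection{Two lemmas}
A \emph{pattern} $\tau$ is a finite family of strings $u$, with colours $i(u)$, lengths $j_u$ and independent indeterminates $y_u$, taken up to relabelling. We abbreviate $d_u,r_u,\kappa_{uv}$ as before, and put $j_{uv}=\min(j_u,j_v)$. The members of $u$ are $x_{u,c}=q^{1-c}y_u$ for $1\le c\le j_u$. The $c$-th \emph{column} of $\tau$ is $\bx_c=\{x_{u,c}:j_u\ge c\}$, and its \emph{height} is $\hgt\tau=\sum_cc\,|\bx_c|$. Write $R|_\tau$ for the value of $R$ on $\tau$. Put
\begin{equation}\label{D}
D_\tau=\prod_c\ \prod_{x\ne x'\in\bx_c}\eta(x/x')\ \cdot\ \prod_{c<c'}\ \prod_{x\in\bx_c,\,x'\in\bx_{c'}}\zeta(x/x').
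\end{equation}
Here and below, products over $x\ne x'$ or $u\ne v$ are over ordered pairs. The $\eta$-factors telescope in $c'$. So $D_\tau$ is a nonzero constant times $D'D''$, where
\[ D'=\prod_{u\ne v}\ \prod_{c<c'}\theta(x_{u,c}/x_{v,c'}),\qquad
D''=\prod_{u\ne v}\ \prod_{c=1}^{j_{uv}}\eta(q^{j_v-c}y_u/y_v). \]
In particular $D_\tau$ is a Laurent polynomial of degree $0$.

\begin{lem}\label{div}
If $R\in\cS^\circ$ vanishes on all patterns of height greater than $\hgt\tau$, then $D_\tau$ divides $R|_\tau$ in the ring of Laurent polynomials in the $y_u$.
\end{lem}
\begin{proof}
The irreducible factors of $D'$ vanish where some $|y_u/y_v|$ lies in $q^{1/2+\ZZ}$. Those of $D''$, and those of the denominators in \eqref{term}, vanish where some $|y_u/y_v|$ lies in $q^\ZZ$. So $D'$ is prime to both.

To see that $D'$ divides $R|_\tau$, it is therefore enough to show that it divides $\prod_{x\prec x'}\theta(x/x')$ for each order $\prec$ allowed by $(*)$. Consider a factor $\theta(x_{u,c}/x_{v,c'})$ of $D'$, with $c<c'$. If $x_{u,c}\prec x_{v,c'}$, it occurs in the product. Otherwise $x_{v,c'-1}\prec x_{v,c'}\prec x_{u,c}$, and the product contains
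\[ \theta(x_{v,c'-1}/x_{u,c})=\theta(x_{u,c}/x_{v,c'}), \]
the equality being (T3). In the first case the earlier variable of the pair used lies in a strictly earlier column than the later one. In the second case it does not. Hence no pair is used twice.

The polynomial $D''$ has no repeated factor, so it remains to show that $R|_\tau$ vanishes on its zeros. At such a zero, two strings $u,v$ of the same colour satisfy $x_{u,c}=q^{-1}x_{v,j_v}$ for some $c\le j_{uv}$, after multiplying $y_u$ by a $d_u$-th root of unity. That multiplication does not change $R|_\tau$. Detach $x_{u,c},\dots,x_{u,j_u}$ from $u$ and append them to $v$. This exhibits the point as a specialisation of another pattern. Its height is greater, because $j_v+1>c$. So $R$ vanishes there.
\end{proof}

\begin{lem}\label{col}
Let $\bx$ have rank $n$, and let $f\in\CC[x^{d_x}:x\in\bx]$ be invariant under colour-preserving permutations. Then
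\[ \varepsilon(f)=f\cdot\prod_{x\in\bx}x^{-(g-1)r_xn}\prod_{x\ne x'}\eta(x/x') \]
defines an element of $\cS^+$. It vanishes whenever two of its variables form a string.
\end{lem}
\begin{proof}
The vanishing comes from $\eta_{ii}(q^{-1})=0$. It gives \eqref{bound} for $j\ge2$. For $j=1$, \eqref{bound} holds because each $x'\ne x$ of the colour of $x$ contributes $-d_x$ to the order in $x$ of the last product.

It remains to prove that $\varepsilon(f)\in\cS^\circ$. As $\prec$ varies, the Laurent polynomials $\Theta_\prec=\prod_{x\prec x'}\theta(x/x')$ have no common zero. Indeed, at a given point one may order the variables by increasing absolute value and apply (T2). By the Nullstellensatz, $1=\sum_\prec b_\prec\Theta_\prec$ with $b_\prec\in\mathcal O(\bx)$. Now
\[ \Theta_\prec\prod_{x\ne x'}\eta(x/x')=\prod_{x\prec x'}\eta(x'/x)\,\eta(q^{-1}x/x')\ \cdot\ \prod_{x\prec x'}\zeta(x/x'). \]
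So $\varepsilon(f)=\sum_\prec b_\prec\Theta_\prec\,\varepsilon(f)$ is a sum of expressions \eqref{term}. Averaging over colour-preserving permutations finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{Hilb}}
Let $\cP_\tau$ be the ring of polynomials in the $y_u^{d_u}$ which are invariant under permutations of strings of equal colour and length. Put
\[ Y_\tau=\prod_uy_u^{-(g-1)r_u\sum_vj_{uv}r_v}, \]
where the sum includes $v=u$. Fix the rank, so that there are finitely many patterns. Let $\cS^+_{\le h}$ consist of the elements of $\cS^+$ of that rank which vanish on all patterns of height greater than $h$. This space is everything for large $h$. It is zero for $h<0$, since a pattern whose strings have length $1$ specialises nothing. We claim that evaluation induces an isomorphism
\begin{equation}\label{gr}
\cS^+_{\le h}/\cS^+_{\le h-1}\ \xrightarrow{\ \sim\ }\ \bigoplus_{\hgt\tau=h}D_\tau Y_\tau\cP_\tau .
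\end{equation}
Injectivity holds by definition.

\emph{The image lies in the right-hand side.} Let $R\in\cS^+_{\le h}$ and $\hgt\tau=h$. By Lemma~\ref{div}, $R|_\tau/D_\tau$ is a Laurent polynomial. It has the invariance properties required in $\cP_\tau$, since $R|_\tau$ and $D_\tau$ do. From \eqref{bound}, \eqref{ordz} and \eqref{D} we get
\begin{align*}
\ord_{y_u}R|_\tau&\ge-(g-1)j_ur_u^2-\sum_{v\ne u}j_uj_v\kappa_{uv},\\
\ord_{y_u}D_\tau&=-\sum_{v\ne u}(j_uj_v-j_{uv})\kappa_{uv}-\sum_{v\ne u,\ i(v)=i(u)}j_{uv}d_u .
\end{align*}
The difference of the right-hand sides is the exponent of $y_u$ in $Y_\tau$.

\emph{Surjectivity.} Let $\hgt\tau=h$. For each $c$ choose $f_c$ as in Lemma~\ref{col}, in variables coloured like $\bx_c$. Put
\[ R=\varepsilon(f_1)*\varepsilon(f_2)*\cdots\in\cS^+, \]
and evaluate it on a pattern $\tau'$. By $(*)$ and Lemma~\ref{col}, a nonzero term assigns the members of each string to factors in strictly increasing order. So the $c$-th member goes to a factor of index at least $c$. Summing over all variables gives $\hgt\tau'\le h$. Equality forces the $c$-th column of $\tau'$ to fill exactly the $c$-th factor, for every $c$. Then $\tau'=\tau$, and only one term survives. Hence $R\in\cS^+_{\le h}$, it vanishes on the other patterns of height $h$, and up to a nonzero constant
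\[ R|_\tau=D_\tau Y_\tau\prod_cf_c(\bx_c). \]
The products $\prod_cf_c(\bx_c)$ span a ring. It contains the power sums of the $y_u^{d_u}$ over the strings of a given colour and of length at least $c$. Taking differences, it contains the power sums over the strings of a given colour and length, and these generate $\cP_\tau$. This proves \eqref{gr}.

Finally, attach to $\tau$ the partition $\lambda$ with $a_j=\sum_{u:\,j_u=j}r_u$. Then $\tau$ has rank $|\lambda|$, and $D_\tau Y_\tau$ has degree $-(g-1)\langle\lambda,\lambda\rangle$. To give $\tau$ together with a symmetrised monomial of $\cP_\tau$ is to give, for each length $j$, a finite multiset of pairs (colour $i$, exponent $md_i$) with $m\ge0$. The generating series of such multisets, by rank and degree, is
\[ \prod_{i\in I}\prod_{m\ge0}\frac1{1-w^{r_i}z^{md_i}}=\exp\Bigl(\sum_{i\in I}\sum_{l\ge1}\frac{w^{lr_i}}{l(1-z^{ld_i})}\Bigr). \]
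Put $k=ld_i$ and $r=r_i/d_i$. By \eqref{orbits} this series is \eqref{Phi}. Summing \eqref{gr} over all heights and ranks gives \eqref{Z}.\qed

\section{The spectral side}\label{spec}

\subsection{Statement}
\begin{thm}\label{Sp}
The Hall algebra has an admissible subalgebra with Hilbert series $Z$.
\end{thm}
Together with Theorem~\ref{G}, this proves Theorem~\ref{formula}. The proof is in \S\ref{pfSp}.

\subsection{Zeros and poles of $L$-functions}
Let $L_{ii'}(s)\in1+s\CC[[s]]$ be the $L$-function of $\rho_i\otimes\rho_{i'}^\vee$, and put
\[ M_{ii'}(s)=q^{(1-g)r_ir_{i'}}\,\frac{L_{ii'}(s)}{L_{ii'}(s/q)}. \]

\begin{prop}\label{L}
There are $\theta_{ii'}$ as in \S\ref{data} such that $M_{ii'}(s)=\zeta_{i'i}(1/s)/\zeta_{ii'}(s)$.
\end{prop}
\begin{proof}
Write $\kappa=\kappa_{ii'}$ and $d=d_i$. Let $p_{ii'}(s)=\prod(1-\alpha s)$, where $\alpha$ runs over the Frobenius eigenvalues on $H^1(X,\rho_i\otimes\rho_{i'}^\vee)$. By Lemma~\ref{weil}, $H^0$ vanishes for $i\ne i'$ and is the permutation representation of a $d$-cycle for $i=i'$. Poincar\'e duality and Grothendieck's formula give
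\[ L_{ii'}=p_{ii'}\quad(i\ne i'),\qquad L_{ii}(s)=\frac{p_{ii}(s)}{(1-s^d)(1-(qs)^d)}. \]
The Euler characteristic is $(2-2g)r_ir_{i'}$, so $\deg p_{ii'}=2\kappa$. By Deligne's theorem \cite{W2}, $|\alpha|=q^{1/2}$. The self-twists of $\rho_i$ and $\rho_{i'}$ show that $p_{ii'}$ is a polynomial in $s^{d_i}$ and in $s^{d_{i'}}$. Both exponents divide $\kappa$.

Put $\Delta_{ii'}=\prod\alpha$. By duality the eigenvalues for $(i',i)$ are the $q/\alpha$. Therefore
\[ p_{ii'}(s)=\Delta_{ii'}s^{2\kappa}\,p_{i'i}\bigl(1/(qs)\bigr),\qquad\Delta_{ii'}\Delta_{i'i}=q^{2\kappa}. \]
For $i=i'$ the cup product on $H^1$ is alternating, so $\Delta_{ii}=q^\kappa$. We can thus choose nonzero constants $b_{ii'}$ with $b_{i'i}=q^{-\kappa}\Delta_{ii'}b_{ii'}$. Then
\[ \theta_{ii'}(s)=b_{ii'}s^{-\kappa}p_{ii'}(s/q) \]
satisfies (T1)--(T3), and $\theta_{i'i}(1/s)/\theta_{ii'}(s)=q^{-\kappa}p_{ii'}(s)/p_{ii'}(s/q)$. This is $M_{ii'}(s)$ when $i\ne i'$. When $i=i'$, the $\eta$-factors multiply it by $q^d(1-(s/q)^d)/(1-(qs)^d)$, which gives $M_{ii}(s)$.
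\end{proof}

\subsection{The constant term formula}
For $f\in\cH$ and variables $x_1,\dots,x_m$ of colours $i_1,\dots,i_m$, put
\[ \hat f(x_1,\dots,x_m)=\sum_{k_1,\dots,k_m\in\ZZ}\langle f,\ \varphi_{i_1,k_1}*\dots*\varphi_{i_m,k_m}\rangle\,x_1^{k_1}\cdots x_m^{k_m}. \]
This is the pairing of $f$ with a cuspidal Eisenstein series. In a nonzero term, $k_1+\dots+k_j$ is the degree of a quotient of a bundle in the support of $f$, so it is bounded below. Thus $\hat f$ is a finite sum of monomials times power series in $x_1/x_2,\dots,x_{m-1}/x_m$. We expand rational functions of $x_a/x_b$, for $a<b$, in this ring of series.

\begin{thm}[Langlands, Gindikin--Karpelevich]\label{CT}
Let $f=f_1*\dots*f_{m'}$ with all $f_a\in\cV$. Then $\hat f(x_1,\dots,x_m)=0$ if $m\ne m'$. If $m=m'$, then
\[ \hat f(x_1,\dots,x_m)=\sum_{w\in\mathfrak S_m}\ \prod_a\hat f_{w(a)}(x_a)\prod_{a<b,\ w(a)>w(b)}M_{i_ai_b}(x_a/x_b). \]
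\end{thm}

This is the formula for the constant term of a cuspidal Eisenstein series in its domain of convergence \cite[II.1.7]{MW}, with the intertwining operators evaluated on spherical vectors \cite{Lan}. See \cite{KSV} for the language of Hall algebras. The factor $q^{(1-g)r_ir_{i'}}$ is the volume of the integral points of the unipotent radical, when its adelic quotient has volume $1$.

We form the shuffle algebra with the $\theta_{ii'}$ of Proposition~\ref{L}.

\begin{prop}[cf.\ \cite{KSV}]\label{iso}
The formula $R_f=\hat f\cdot\prod_{a<b}\zeta(x_a/x_b)$ defines an isomorphism of graded algebras $\cH\to\cS^\circ$.
\end{prop}
\begin{proof}
The bilinear form is nondegenerate on each $\cV_{n,e}$. So by Proposition~\ref{cusp}, $f\mapsto\hat f$ is a bijection from $\cV$ onto the elements of $\cS$ in one variable. For $f=f_1*\dots*f_m$ with $f_a\in\cV$, Theorem~\ref{CT} and Proposition~\ref{L} give
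\[ R_f=\sum_{w\in\mathfrak S_m}\prod_a\hat f_{w(a)}(x_a)\prod_{w(a)<w(b)}\zeta(x_a/x_b)=R_{f_1}*\dots*R_{f_m}. \]
By \eqref{gen}, the map is a homomorphism onto $\cS^\circ$. If $R_f=0$, then $f$ is orthogonal to all products of cusp forms. By \eqref{gen} again, $f=0$.
\end{proof}

\subsection{Proof of Theorem \ref{Sp}}\label{pfSp}
Let $\cK=\{f\in\cH:R_f\in\cS^+\}$. By Proposition~\ref{iso} and Theorem~\ref{Hilb}, this is a graded subalgebra with Hilbert series $Z$. In particular it satisfies (A3).

For (A1), let $f=\delta_\cE$ with $\nu_{\min}(\cE)\ge0$. All quotients of $\cE$ have nonnegative degree. So every monomial of $\hat f$ has nonnegative total degree in $x_1,\dots,x_j$. By \eqref{ordz}, every monomial of the Laurent polynomial $R_f$ has total degree at least $-\sum_{a\le j<b}\kappa_{i_ai_b}$ in these variables. Specialising them to a string gives \eqref{bound}.

For (A2), it suffices by \eqref{gen} to treat $h=\varphi_{i',k}$. Let $f\in\cK$ and let $x'$ have colour $i'$. By definition $\widehat{\partial_hf}(x_1,\dots,x_m)=[x'^k]\,\hat f(x_1,\dots,x_m,x')$. Hence
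\[ R_{\partial_hf}(x_1,\dots,x_m)=[x'^k]\Bigl(R_f(x_1,\dots,x_m,x')\prod_{a=1}^m\zeta(x_a/x')^{-1}\Bigr), \]
where $\zeta_{ii'}(s)^{-1}$ is expanded in $s^{\kappa_{ii'}}\CC[[s]]$. Only finitely many terms contribute. Specialise $x_1,\dots,x_j$ to a string of colour $i$. The bound \eqref{bound} for $R_f$ is lower by $j\kappa_{ii'}$ than the one required of $R_{\partial_hf}$. Every term of the product of the $\zeta^{-1}$ is divisible by $y^{j\kappa_{ii'}}$, which makes up the difference. So $\partial_hf\in\cK$.\qed

\section{Analysis of the number of $\ell$-adic local systems}\label{last}

\subsection{The polynomial $A_{g,n}$}
Let $\psi_k$ be the substitution that raises every variable to the $k$-th power, and put $\Log=\sum_{k\ge1}\frac{\mu(k)}k\psi_k\circ\log$. Writing $a$ and $l$ for the arm and leg of a box, define
\[ \Omega=\sum_\lambda T^{|\lambda|}\prod_{\square\in\lambda}\frac{\prod_{i=1}^g(v^{a+1}-z_it^l)(v^a-z_i^{-1}t^{l+1})}{(v^{a+1}-t^l)(v^a-t^{l+1})},
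\qquad\sum_{n\ge1}H_nT^n=(t-1)(1-v)\Log\Omega . \]

\begin{thm}[Schiffmann \cite{Sch}, Mellit {\cite[Theorem 1.1]{Me}}]\label{SM}
Each $H_n$ is a Laurent polynomial in $t,v,z_1,\dots,z_g$. Put $A_{g,n}=H_n|_{v=1}$. The number of geometrically indecomposable bundles of rank $n$ and degree $e$ on $X_1$ is $A_{g,n}(q,\sigma_1,\dots,\sigma_g)$.
\end{thm}

For $(n,e)=1$ this number is $A_{n,e}(X_1)$. Indeed, the indecomposable summands over $X$ of an indecomposable bundle on $X_1$ are Galois conjugate, so their number divides $n$ and $e$.

The next lemma is known; see \cite{Sch}, \cite{HRV}, and the argument of Mellit reported in \cite{Yu}. We derive it from the formula. Let $B$ be the completion of $\ZZ[z_i,tz_i^{-1}:1\le i\le g]$ with respect to the weight. As $J$ is an invariant unit of $B$,
\begin{equation}\label{quot}
\text{if $P\in\cR_g$ and $P/J$ is a Laurent polynomial, then $P/J\in\cR_g$.}
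\end{equation}

\begin{lem}\label{A}
The polynomial $A_{g,n}$ lies in $J\cR_g$, and its part of highest weight is $t^{(g-1)n^2+1}$. The value of $A_{g,n}/J$ at $(1,\dots,1)$ is $\mu(n)n^{2g-3}$.
\end{lem}
\begin{proof}
The denominators of $\Omega$ are units of $B((v^{-1}))$. Every series in $1+TB((v^{-1}))[[T]]$ is a product of factors $(1-m)^{-c}$, with $m$ a monomial and $c\in\ZZ$, and $\Log(1-m)^{-c}=cm$. So $H_n\in B((v^{-1}))$. Moreover $\Omega$ is symmetric in the $z_i$ and invariant under $z_i\mapsto tv/z_i$. Hence $A_{g,n}\in\cR_g$.

Give $v$ weight $0$. The term of $\Omega$ indexed by $\lambda$ has highest weight $2(g-1)\sum_\square(2l+1)$, and $\sum_\square(2l+1)$ is the sum of the squares of the column lengths. So the highest weight in $[T^n]\Log\Omega$ comes only from the single column with $n$ boxes. Its leading part is $t^{(g-1)n^2}/(1-v)$, so that of $H_n$ is $t^{(g-1)n^2+1}$.

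Every nonempty partition has a box with $a=l=0$. So $\Omega$ becomes $1$ under each substitution $z_i=v$ or $z_i=t$. These substitutions commute with the $\psi_k$. Hence $\tilde J=\prod_i(v-z_i)(1-t/z_i)$ divides $H_n$, and $A_{g,n}\in J\cR_g$ by \eqref{quot}.

Finally we evaluate $H_n/\tilde J$ along $z_i=1$, $v=t^{-1}$, and let $t\to1$. Put $\xi(t)=(t-1)^2/t$. Then $(t-1)(1-v)=\xi$ and $\tilde J=\xi^g$, and a box contributes $\bigl(t^{-2a-1}(1-t^{a+l+1})^2\bigr)^{g-1}$. So $[T^m]\log\Omega$ vanishes to order at least $(2g-2)m$ at $t=1$, and it equals $\xi^{g-1}$ for $m=1$. In $H_n/\tilde J=\xi^{1-g}[T^n]\Log\Omega$, only the term $k=n$ survives in the limit. It is
\[ \frac{\mu(n)}n\Bigl(\frac{\xi(t^n)}{\xi(t)}\Bigr)^{g-1}\longrightarrow\ \mu(n)n^{2g-3}.\qedhere \]
\end{proof}

\subsection{Proof of the first part of Theorem \ref{main}}
Put $e=n(n-1)\gamma+1$, which is prime to $n$. Replace the numbers $C_r(X_k)$ in \eqref{Phi} by indeterminates $c_{r,k}$, and let
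\[ U_n=[T^nz^e]\log Z\in\QQ[c_{r,k}:r,k\ge1]. \]
This polynomial depends only on $g$ and $n$. Theorem~\ref{formula} says that $A_{n,e}(X_1)=U_n\bigl(C_r(X_k)\bigr)$.

\begin{lem}\label{U}
\begin{enumerate}
\item $U_n$ has no constant term, and each of its monomials $\prod_sc_{r_s,k_s}$ satisfies $\sum_sr_sk_s\le n$.
\item The linear part of $U_n$ is $\sum_{r\mid n}c_{r,1}$.
\item For any $P_1,P_2,\ldots\in\cR_g$, the value of $U_n$ at $c_{r,k}=\psi_kP_r$ lies in $\cR_g$.
\end{enumerate}
\end{lem}
\begin{proof}
The monomials of $\Phi_a$ satisfy $\sum_sr_sk_s=a$, which gives (1). The linear part of $\log Z$ is that of $Z$. It comes from the partitions $(j^a)$ and equals
\[ \sum_{j,r,k\ge1}\frac{c_{r,k}}k\cdot\frac{T^{jrk}z^{-(g-1)jr^2k^2}}{1-z^k}. \]
In the term indexed by $(j,r,k)$, all exponents of $T$ and $z$ are divisible by $k$. So only $k=1$ contributes to $T^nz^e$, and (2) follows.

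For (3), write $P_r=\sum_mp_{r,m}\,m$ as an integral combination of monomials. The series \eqref{Phi} becomes $\prod_{r,m}\prod_{l\ge0}(1-mw^rz^l)^{-p_{r,m}}$, so $Z\in1+T\cR_g((z))[[T]]$. Now $nU_n$ and $eU_n$ are coefficients of $Z^{-1}T\,\partial Z/\partial T$ and $Z^{-1}z\,\partial Z/\partial z$. Both lie in $\cR_g$, and $(n,e)=1$.
\end{proof}

By (1) and (2), $U_n=c_{n,1}+U_n'$, where $U_n'$ involves only the $c_{r,k}$ with $r<n$. Define recursively
\begin{equation}\label{rec}
P_{g,n}=A_{g,n}-U_n'(\psi_kP_{g,r}).
\end{equation}
Lemma~\ref{A} and Lemma~\ref{U}(3), applied with $P_n=0$, show that $P_{g,n}\in\cR_g$.

Assume the counting formula of Theorem~\ref{main} in ranks less than $n$, for all curves. Theorems~\ref{formula} and~\ref{SM} then give $C_n(X_1)=P_{g,n}(q,\sigma_1,\dots,\sigma_g)$ for all curves. Applying this to $X_k$ over $\FF_{q^k}$ gives the formula for every $k$. Uniqueness holds because an invariant Laurent polynomial that vanishes at the Weil numbers of all curves of genus $g$ over finite fields is zero \cite[Appendix B]{Sch}.

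Put $\beta(r)=(g-1)r^2+1$. Since $g\ge2$, we have $\beta(r+r')>\beta(r)+\beta(r')$ for $r,r'\ge1$. By Lemma~\ref{U}(1), every monomial $\prod_sc_{r_s,k_s}$ of $U_n'$ therefore satisfies $\sum_sk_s\beta(r_s)<\beta(n)$. By induction, the second term of \eqref{rec} has weight less than $2\beta(n)$. So $P_{g,n}$ has the same part of highest weight as $A_{g,n}$, namely $t^{\beta(n)}$.\qed

\subsection{Proof of the second part of Theorem \ref{main}}
The polynomial $J$ divides each $\psi_kJ$, and $U_n'$ has no constant term. By induction, \eqref{rec}, Lemma~\ref{A} and \eqref{quot} give $Q_{g,n}\in\cR_g$. The value of $J$ at $(q^k,\sigma_1^k,\dots,\sigma_g^k)$ is $|\mathrm{Pic}^0_{X_1}(\FF_{q^k})|$. The value of $Q_{g,n}$ there is thus rational. It is also an algebraic integer, so it is an integer.

Divide the identity $A_{g,n}=U_n(\psi_kP_{g,r})$ by $J$ and evaluate at $(1,\dots,1)$. The nonlinear monomials of $U_n$ give multiples of $J^2$, so they contribute $0$. Lemmas~\ref{A} and~\ref{U}(2) leave
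\[ \mu(n)n^{2g-3}=\sum_{r\mid n}Q_{g,r}(1,\dots,1). \]
M\"obius inversion gives the stated value of $Q_{g,n}(1,\dots,1)$.\qed

\end{document}
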